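\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\bx}{\mathbf{x}}
\newcommand{\bv}{\mathbf{v}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\bA}{\mathbf{A}}
\newcommand{\bE}{\mathbf{E}}
\newcommand{\bF}{\mathbf{F}}
\newcommand{\bI}{\mathbf{I}}
\newcommand{\bJ}{\mathbf{J}}
\newcommand{\bM}{\mathbf{M}}
\newcommand{\bQ}{\mathbf{Q}}
\newcommand{\bR}{\mathbf{R}}
\newcommand{\bS}{\mathbf{S}}
\newcommand{\bU}{\mathbf{U}}
\newcommand{\bV}{\mathbf{V}}
\newcommand{\bW}{\mathbf{W}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\eps}{\varepsilon}
\newcommand{\bits}{\{0,1\}}
\DeclareMathOperator{\ex}{ex}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}

\title{Entropic Uncertainty: Block-Spreading and Explicit Bases}
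\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider entropic uncertainty relations for a fixed number of orthonormal bases of $\CC^N$, with $N$ large. Two unbiased bases force an average entropy of $\frac12\log N$. A bounded number of random bases force $(1-\eps)\log N$, but the known explicit families with this property grow with $N$. For every $\eps>0$ and all large $N=2^n$, we construct $2^{O(\log^2(1/\eps))}$ explicit bases in which every unit vector has average entropy at least $(1-\eps)\log N$. The number of bases does not depend on the dimension, and each is implemented by a quantum circuit of size polynomial in $n$. We also show that three explicit bases, built from the characters of a prime field, already pass the constant $1/2$ and reach $14/27$. The main construction controls how the energy of a vector is distributed over blocks of coordinates. It yields explicit locking of all but an $\eps$ fraction of a message with a key of constant length.
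\end{abstract}

\section{Introduction}

We consider the problem of finding a few orthonormal bases of $\CC^N$ such that every vector is spread out in most of them. Given unitary matrices $\bU_1,\ldots,\bU_t$, the quantity of interest is
\begin{equation}\label{eq:def}
\overline H(\bU_1,\ldots,\bU_t)=\min_{\|\bx\|_2=1}\ \frac1t\sum_{i=1}^t H(\bU_i\bx),
\end{equation}
where $H(\bv)$ is the Shannon entropy of the distribution $(|v_\ell|^2)_\ell$. Choosing $\bx$ in one of the bases shows that $\overline H\le(1-1/t)\log N$. For $t=2$, unbiased bases attain this bound \cite{MU}. Adding unbiased bases need not help: the value remains $\frac12\log N$ for large families of them in square dimensions \cite{BW}, and $(\frac12+o(1))\log N$ for triples of the standard ones in prime dimensions \cite{Amb}.

Whether a fixed number of bases can do better, and which bases do so, is a central question of the survey of Wehner and Winter \cite{WW}. Existence is now understood. After the work of \cite{HLSW} on polylogarithmic $t$, Fawzi, Hayden, and Sen \cite{FHS} showed that a bounded number of random bases give $(1-\eps)\log N$, and the sharp value $(1-1/t)\log N-O(1)$ was obtained in \cite{ALPZ}. The best explicit construction is also in \cite{FHS}, and builds on Indyk's embedding of $\ell_2$ into $\ell_1$ \cite{Ind}. For fixed $\eps$ it uses a number of bases polynomial in $\log N$. To our knowledge, no explicit family of bounded size has been shown to achieve $c\log N$ as $N\to\infty$ for any $c>1/2$. The related square-root barrier for restricted isometries has been passed \cite{BDFKK,KM}, but those results concern sparsity up to the power $2/3$ of the dimension.

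The present paper gives explicit families of bounded size for every $c<1$. We obtain $\overline H\ge(1-\eps)\log N$ with $t=2^{O(\log^2(1/\eps))}$ bases (Theorem~\ref{thm:ent}), and $\overline H\ge(\frac{14}{27}-o(1))\log N$ with three bases (Theorem~\ref{thm:three}). We also reduce the number of bases in the metric uncertainty relation of \cite{FHS} with short blocks (Theorem~\ref{thm:metric}). We do not match random bases, which need only $t=O(1/\eps)$ and reach $2/3$ for $t=3$.

Our setting resembles the treatment of block-sparsity by Eldar and B\"olcskei \cite{EB}. There, a vector is described by the Euclidean norms of its blocks, a matrix is controlled by the spectral norms of its blocks, and the basis inside each block can be changed freely. A similar spectral norm bound gives our basic uncertainty relation. We spread a vector first across blocks and then within them. This recursion was used with extractors in \cite{Ind,FHS}, and the seed of the extractor is what makes $t$ grow there. We show that condensers suffice, and their seed can be bounded. Earlier, Guruswami, Lee, and Razborov \cite{GLR} used sum-product expanders of bounded degree to construct subspaces whose vectors keep a small part of their energy outside every small set. For (\ref{eq:def}), almost all of the energy has to lie outside.

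\medskip
\noindent{\bf Notation.} Vectors and matrices are set in boldface. We write $\bA^H$ for the conjugate transpose, $\rho(\bA)$ for the spectral norm, $\otimes$ for the Kronecker product, and $\bE_T$ for the projector onto the coordinates in a set $T$. The all-ones vector and matrix are $\one$ and $\bJ$. Logarithms are to base $2$. Statistical distance is half the $\ell_1$ distance. A distribution has min-entropy at least $h$ if all its values are at most $2^{-h}$. The letter $C$ denotes a constant that may change between statements, and it is absolute unless stated otherwise. The error parameters $\eps$ and $\eta$ in our constructions lie in $(0,1/2]$.

\section{Block-Spreading}

{\bf Excess.} For a distribution $P$ on $M$ points and $\Delta\ge0$, let
\[
\ex_\Delta(P)=\sum_\ell\max\{P(\ell)-2^\Delta/M,\,0\}.
\]
This is a convex function of $P$, and it is at most the total mass of the points with $P(\ell)>2^\Delta/M$. We call $\widetilde P=\min\{P,2^\Delta/M\}$ the truncation of $P$ at level $\Delta$. Its mass is $1-\ex_\Delta(P)$.

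\begin{proposition}\label{prop:ex}
\begin{enumerate}
\item[(a)] $\ex_\Delta(P)$ is the least statistical distance from $P$ to a distribution bounded by $2^\Delta/M$.
\item[(b)] If $P$ is a distribution on a product set, with first marginal $P_1$, then $\ex_\Delta(P_1)\le\ex_\Delta(P)$ and
\[
\ex_{\Delta+\Delta'}(P)\le\ex_\Delta(P_1)+\sum_\ell P_1(\ell)\ex_{\Delta'}(P(\cdot\,|\,\ell)).
\]
\item[(c)] The entropy of $P$ is at least $(1-\ex_\Delta(P))(\log M-\Delta)-1$.
\end{enumerate}
\end{proposition}
\begin{proof}
For (a), the mass above $2^\Delta/M$ must be moved, and there is room for it because $\Delta\ge0$. The first claim in (b) follows from (a) by taking marginals. For the second, multiply the truncation of $P_1$ at level $\Delta$ by the truncations of the conditional distributions at level $\Delta'$. The product lies below the truncation of $P$ at level $\Delta+\Delta'$, and its missing mass is at most the right-hand side. For (c), put $a=1-\ex_\Delta(P)$. Then $P$ is a mixture in which $\widetilde P/a$ has weight $a$. By concavity its entropy is at least $a(\log M-\Delta+\log a)$, and $a\log a\ge-1$.
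\end{proof}

\noindent{\bf Block-spreading.} Let $N=2^n$, and index the coordinates by $\bits^n$. The first $k$ bits divide $\bx\in\CC^N$ into blocks $\bx[\ell]$, $\ell\in\bits^k$, of length $2^{n-k}$. For a unit vector, we refer to $(\|\bx[\ell]\|_2^2)_\ell$ as the distribution of its first $k$ bits.

A finite list $\U$ of $N\times N$ unitary matrices is \emph{$(\Delta,\eps)$-spreading on $k$ bits} if, for every unit vector $\bx$, the distribution $P_{\bU}$ of the first $k$ bits of $\bU\bx$ satisfies
\[
\frac1{|\U|}\sum_{\bU\in\U}\ex_\Delta(P_{\bU})\le\eps .
\]
When $k=n$ we simply say $(\Delta,\eps)$-spreading. The list consisting of $\bI$ alone is $(n,0)$-spreading.

\begin{proposition}\label{prop:comp}
Let $\U$ act on $\CC^{2^n}$ and be $(\Delta,\eps)$-spreading on $k$ bits. Let $\V$ act on $\CC^{2^{n-k}}$ and be $(\Delta',\eps')$-spreading on $k'$ bits. Then the list of all products $(\bI\otimes\bV)\bU$ is $(\Delta+\Delta',\eps+\eps')$-spreading on $k+k'$ bits.
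\end{proposition}
\begin{proof}
The matrix $\bI\otimes\bV$ preserves the block norms of $\bv=\bU\bx$. Given that the first $k$ bits equal $\ell$, the next $k'$ bits are distributed as the first $k'$ bits of $\bV\bv[\ell]/\|\bv[\ell]\|_2$. The block $\bv[\ell]$ does not depend on $\bV$. Apply Proposition~\ref{prop:ex}(b), and average over $\bV$ and then over $\bU$.
\end{proof}

\noindent{\bf Problem statement.} We call a list \emph{explicit} if, from its parameters and an index $i$, a circuit for $\bU_i$ can be computed deterministically in time polynomial in $n$. The circuits use Hadamard, phase, and Toffoli gates, with work qubits that are returned to their initial state. By Proposition~\ref{prop:ex}(c), our task is to find explicit $(\eps n,\eps)$-spreading lists whose size depends only on $\eps$.

\section{Uncertainty Relations for Several Bases}

We first apply a block norm estimate like that of \cite{EB}, regarding the vectors selected from each basis as one block. Bounds of this kind also appear in \cite{Ind,FHS}. The coherence of $\bU_1,\ldots,\bU_t$ is the largest modulus of an entry of $\bU_i\bU_j^H$, $i\ne j$.

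\begin{lemma}\label{lem:unc}
Let $\bU_1,\ldots,\bU_t$ have coherence $\mu$, and let $\bQ_i=\bU_i^H\bE_{T_i}\bU_i$. Then
\[
\rho(\bQ_i\bQ_j)\le\mu\sqrt{|T_i||T_j|}\quad(i\ne j),\qquad
\rho\Big(\sum_i\bQ_i\Big)\le1+(t-1)\max_{i\ne j}\rho(\bQ_i\bQ_j).
\]
\end{lemma}
\begin{proof}
The first norm is that of a $|T_i|\times|T_j|$ submatrix of $\bU_i\bU_j^H$. For the second, let $\bA=[\bQ_1\ \cdots\ \bQ_t]$. Then $\sum_i\bQ_i=\bA\bA^H$ has the same norm as the Hermitian matrix $\bA^H\bA$, whose blocks are $\bQ_i\bQ_j$. This norm is at most the largest row sum of the norms of the blocks.
\end{proof}

\subsection{Unbiased bases}\label{sec:mub}

We recall the construction of \cite{WF}. Identify $\bits^m$ with $\FF_{2^m}$. For $a\in\FF_{2^m}$, let $\bM_a$ be the symmetric $0/1$ matrix of the bilinear form $\operatorname{Tr}(ayy')$. Let $\bV_a$ be the normalized Walsh--Hadamard matrix multiplied on the right by $\operatorname{diag}(\mathrm{i}^{\,y^T\bM_ay})$. These matrices are explicit.

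For $a\ne a'$, the matrix $\bM=\bM_a-\bM_{a'}$ is invertible modulo $2$, and $y^T\bM y$ modulo $4$ depends only on $y$ modulo $2$. Hence, for every $z$,
\[
\Big|\sum_y \mathrm{i}^{\,y^T\bM y}(-1)^{z^Ty}\Big|^2
=\sum_h \mathrm{i}^{\,h^T\bM h}(-1)^{z^Th}\sum_y(-1)^{y^T\bM h}=2^m .
\]
The $\bV_a$ therefore have coherence $2^{-m/2}$.

\subsection{Three bases}

Let $p$ be an odd prime, $N=p-1$, and $\omega=\exp(2\pi\mathrm{i}/p)$. Index the coordinates by $\FF_p^*$, and let $\bF_{z,y}=\omega^{zy}/\sqrt p$ for $z,y\in\FF_p^*$. Define
\begin{equation}\label{eq:three}
\bU_1=\bI,\qquad \bU_2=\bF+\frac{\bJ}{p-\sqrt p},\qquad
(\bU_3)_{\chi,y}=\frac{\chi(y)\,\omega^{y^2}}{\sqrt{p-1}},
\end{equation}
where $\chi$ ranges over the characters of $\FF_p^*$.

We have $\bF^H\bF=\bI-\bJ/p$ and $\bF\one=\bF^H\one=-\one/\sqrt p$. Thus $\bU_2$ fixes $\one$ and maps $\one^\perp$ isometrically onto itself, so it is unitary. The matrix $\bU_3$ is unitary by orthogonality of characters. Weil's bound $|\sum_{y\ne0}\chi(y)\omega^{y^2-zy}|\le2\sqrt p$ shows that the three bases have coherence $O(p^{-1/2})$.

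\begin{theorem}\label{thm:three}
The bases (\ref{eq:three}) satisfy $\overline H(\bU_1,\bU_2,\bU_3)\ge(\frac{14}{27}-o(1))\log N$ as $p\to\infty$.
\end{theorem}

The proof is in Section~\ref{sec:three}. It combines Lemma~\ref{lem:unc} with a sum-product estimate.

\section{Efficient Constructions}

Our main construction is summarized in the following theorem, proved in Section~\ref{sec:main}. The size of the list depends on $n$ only through the ratio $n/\Delta$.

\begin{theorem}\label{thm:main}
Let $C\log(1/\eps)\le\Delta\le n/2$, and put $L=\lceil\log(n/\Delta)\rceil$. There is an explicit $(\Delta,\eps)$-spreading list of at most $(L/\eps)^{CL}$ unitary matrices on $\CC^{2^n}$.
\end{theorem}

\subsection{Entropy bounds}

\begin{theorem}\label{thm:ent}
For $n\ge C\eps^{-1}\log(1/\eps)$ there is an explicit list of $t\le2^{C\log^2(1/\eps)}$ unitary matrices on $\CC^{2^n}$ with
\[
\overline H(\bU_1,\ldots,\bU_t)\ge(1-\eps)n .
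\]
\end{theorem}
\begin{proof}
Apply Theorem~\ref{thm:main} with error $\eps/3$ and $\Delta=\eps n/3$, so that $L=\lceil\log(3/\eps)\rceil$. By Proposition~\ref{prop:ex}(c), the average entropy is at least $(1-\eps/3)^2n-1\ge(1-\eps)n$.
\end{proof}

Theorem~\ref{thm:ent} has an operational meaning through the locking argument of \cite{DHLST}. Encode a uniform $n$-bit message $\ell$ as the $\ell$th column of $\bU_i^H$, where the key $i$ is uniform. Any measurement can be refined to one with rank-one elements. Given an outcome proportional to $\bx\bx^H$, with $\|\bx\|_2=1$, the pair $(i,\ell)$ has probability $|(\bU_i\bx)_\ell|^2/t$. The message then has conditional entropy at least $\overline H$. Thus a measurement made without the key yields at most $\eps n$ bits of mutual information, while a key of $O(\log^2(1/\eps))$ bits reveals all $n$. The explicit scheme of \cite{DHLST}, with a one-bit key, leaks $n/2$ bits.

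\subsection{Uniform block norms}

With more bases, the block norms can be made nearly equal. This is the metric uncertainty relation of \cite{FHS}. The proof is in Section~\ref{sec:metric}.

\begin{theorem}\label{thm:metric}
For $n\ge C\log(1/\eps)$ there is an explicit list of $t\le(\eps^{-1}\log n)^{C\log n}$ unitary matrices on $\CC^{2^n}$ that is $(0,\eps)$-spreading on $k$ bits, for some $k\ge n-C\log(1/\eps)$.
\end{theorem}

For fixed $\eps$, the blocks have bounded length and $\log t=O(\log n\log\log n)$. The explicit construction in \cite{FHS} with $n-k$ polylogarithmic in $n$ has $\log t=O(\log^2n)$.

\section{Proof of Theorem \ref{thm:main}}\label{sec:main}

We first construct a condenser whose seed length is $O(\log(1/\eps))$. We use it to reach $\Delta=\beta n$ for any fixed $\beta$, and then show how to halve $\Delta$ at a cost independent of $n$.

Every matrix below is a product of polynomially many factors of two kinds. These are the matrices of Section~\ref{sec:mub} acting on some of the bits, and permutations of $\bits^n$ that are computable and invertible in polynomial time. All the lists are therefore explicit.

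\subsection{Condensing with a short seed}

We rely on the following somewhere condenser.

\begin{proposition}[\cite{BKSSW,Zuc}]\label{prop:sw}
For every $\beta_0\in(0,1/2)$ there are an integer $\Lambda\ge1$ and $\gamma_0>0$ such that the following holds for all large $m$. There are polynomial-time maps $g_1,\ldots,g_\Lambda:\bits^m\to\bits^{m'}$, with $\gamma_0m\le m'\le m$. Whenever $Y$ has min-entropy at least $m/3$, the tuple $(g_1(Y),\ldots,g_\Lambda(Y))$ is within statistical distance $2^{-\gamma_0m}$ of a mixture of distributions in each of which some component has min-entropy at least $(1-\beta_0)m'$.
\end{proposition}

Merging the components gives a condenser with a constant seed, as observed by Raz \cite{Raz}. To control the dependence on the error, we use the curve merger of \cite{DW} with the multiplicity argument of \cite{DKSS}. Random translations, as in \cite{EOT}, adapt that argument to components that are not uniform. A \emph{curve} is an $r$-tuple of univariate polynomials over $\FF_q$ of degree at most $\Lambda$.

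\begin{lemma}\label{lem:kak}
Let $q\ge4$ and $K\subseteq\FF_q^r$. Call a curve $c$ rich if $c(u)\in K$ for at least $\eta q$ values $u\in\FF_q$. The set $G$ of points on rich curves satisfies
\[
|G|\le 2r(\log q)\,(2\Lambda/\eta)^r\,|K| .
\]
\end{lemma}
\begin{proof}
Assume $G\ne\emptyset$, and let $s=\lfloor(q^r/|G|)\,r\ln q\rfloor+1$. The expected number of points missed by $s$ independent random translates of $G$ is at most $q^r\exp(-s|G|/q^r)<1$. Fix $s$ translates that cover $\FF_q^r$, and let $K'$ be the union of the same translates of $K$. Every point now lies on a curve that takes values in $K'$ for at least $\eta q$ arguments.

We use three facts about multiplicities \cite{DKSS}. A Hasse derivative of order $j$ lowers the multiplicity of a zero by at most $j$. Composition with a curve does not lower it. The multiplicities of a nonzero polynomial of degree at most $D$ sum to at most $Dq^{r-1}$ over $\FF_q^r$.

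Let $\nu$ be a positive integer, and let $D$ be the largest integer less than $\eta q\nu/\Lambda$. Suppose that a nonzero polynomial of degree at most $D$ vanishes on $K'$ with multiplicity $2\nu$. Take a Hasse derivative of order less than $\nu$, and compose it with one of the above curves. The result has degree at most $\Lambda D$ and at least $\eta q\nu>\Lambda D$ zeros counted with multiplicity, so it is zero. The polynomial therefore has multiplicity at least $\nu$ at every point. This forces $D\ge q\nu$, a contradiction.

Counting coefficients and linear constraints now gives
\[
|K'|\binom{2\nu+r-1}{r}\ge\binom{D+r}{r}.
\]
Letting $\nu\to\infty$, we obtain $s|K|\ge|K'|\ge(\eta q/(2\Lambda))^r$. The claim follows from $s\le2(q^r/|G|)\,r\log q$.
\end{proof}

\begin{lemma}\label{lem:cond}
For every $\beta\in(0,1)$ there are $C,\gamma>0$ with the following property. If $m\ge C\log(1/\eps)$, there are $q\le\eps^{-C}$ polynomial-time maps $f_u:\bits^m\to\bits^k$, with $\gamma m\le k\le m$, such that
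\[
\frac1q\sum_u\ex_{\beta k}(f_u(Y))\le\eps
\]
for every $Y$ of min-entropy at least $m/3$. Here $f_u(Y)$ stands for its distribution.
\end{lemma}
\begin{proof}
Apply Proposition~\ref{prop:sw} with $\beta_0=\beta/8$. Let $q$ be the least power of two with $q\ge(4\Lambda/\eps)^{4/\beta}$. Put $r=\lfloor m'/\log q\rfloor$ and $k=r\log q$. For large $C$ we have $k\ge m'/2$.

Keep the first $k$ bits of each $g_a$, and regard them as a point of $\FF_q^r$. A component of min-entropy $(1-\beta/8)m'$ retains min-entropy at least $k-\beta m'/8\ge(1-\beta/4)k$. Let $c_y$ be the Lagrange interpolant taking the values $g_1(y),\ldots,g_\Lambda(y)$ at $\Lambda$ fixed elements of $\FF_q$. Set $f_u(y)=c_y(u)$ for $u\in\FF_q$.

Let $K$ consist of the points that have probability greater than $2^{-(1-\beta)k}$ under at least one $f_u(Y)$. Then $|K|\le q2^{(1-\beta)k}$. It suffices to show that $c_Y(u)\in K$ with probability at most $\eps$ when $u$ is uniform. Lemma~\ref{lem:kak} with $\eta=\eps/2$ gives
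\[
|G|\le2k\,2^{\beta k/4}|K|\le2kq\,2^{(1-3\beta/4)k}.
\]
If $c_Y$ is rich, then all the points $g_a(Y)$ lie in $G$. This event has probability at most
\[
2^{-\gamma_0m}+|G|\,2^{-(1-\beta/4)k}\le2^{-\gamma_0m}+2kq\,2^{-\beta k/2}\le\eps/2
\]
for large $C$. If $c_Y$ is not rich, then $c_Y(u)\in K$ for less than an $\eps/2$ fraction of the $u$.
\end{proof}

\subsection{Spreading across and within blocks}

\begin{lemma}\label{lem:piece}
For every $\beta\in(0,1)$ there are $C,\gamma>0$ such that, for $n\ge C\log(1/\eps)$, some explicit list of at most $\eps^{-C}$ unitary matrices on $\CC^{2^n}$ is $(\beta k,\eps)$-spreading on $k$ bits, with $k\ge\gamma n$.
\end{lemma}
\begin{proof}
Let $m=\lfloor n/2\rfloor$, and write indices as $(w,y)\in\bits^{n-m}\times\bits^m$. Take $s=\lceil4/\eps\rceil$ of the unbiased bases on $\CC^{2^m}$, denoted $\bV_1,\ldots,\bV_s$. Take the maps $f_u$ of Lemma~\ref{lem:cond} with error $\eps/2$. Let $\bS_u$ be the permutation that adds $f_u(y)$ modulo $2$ to the first $k$ bits of $w$ and keeps the other bits. Our list consists of all products $\bS_u(\bI\otimes\bV_j)$.

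Fix a unit vector $\bx$ and a nonzero block $\bx[w]$. Let $P_{j,w}$ be the distribution on $\bits^m$ defined by $\bV_j\bx[w]/\|\bx[w]\|_2$. At most $2^{m/3}$ points have $P_{j,w}(y)>2^{-m/3}$. Lemma~\ref{lem:unc}, applied to these sets, gives
\[
\frac1s\sum_j\ex_{2m/3}(P_{j,w})\le\frac1s+2^{-m/6}\le\frac\eps2 .
\]
By Proposition~\ref{prop:ex}(a), we can replace each $P_{j,w}$ by a distribution of min-entropy at least $m/3$, at an average cost of $\eps/2$ in statistical distance. The replacement does not depend on $u$. By Lemma~\ref{lem:cond}, the image of $P_{j,w}$ under $f_u$ therefore has $\ex_{\beta k}$ at most $\eps$ on average over $j$ and $u$.

The distribution of the first $k$ bits of $\bS_u(\bI\otimes\bV_j)\bx$ is a mixture of translates of these images, with weights $\|\bx[w]\|_2^2$. Convexity of the excess completes the proof.
\end{proof}

\begin{lemma}\label{lem:base}
For every $\beta\in(0,1)$ there is $C>0$ such that, for $n\ge C\log(1/\eps)$, some explicit list of at most $\eps^{-C}$ unitary matrices on $\CC^{2^n}$ is $(\beta n,\eps)$-spreading.
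\end{lemma}
\begin{proof}
Let $\gamma$ be given by Lemma~\ref{lem:piece} for $\beta/2$, and put $R=\lceil\gamma^{-1}\ln(2/\beta)\rceil$. While more than $\beta n/2$ bits remain, apply that lemma with error $\eps/R$ to the remaining bits, and combine the lists by Proposition~\ref{prop:comp}. Each round treats at least a $\gamma$ fraction of the remaining bits, so there are at most $R$ rounds. Together they contribute at most $\beta n/2$ to $\Delta$. Using the identity on the last bits contributes at most another $\beta n/2$. Since $R$ depends only on $\beta$, the size of the list and the condition on $n$ have the stated form.
\end{proof}

\subsection{Halving step}

The next step follows the pattern of the zig-zag product \cite{RVW}, with a spreading list in place of the small graph.

We use the Margulis--Gabber--Galil expander \cite[Section 8]{HLW}. It is given by eight affine permutations of $(\mathbb Z/v\mathbb Z)^2$, for any $v$, whose average has norm at most $5\sqrt2/8$ on $\one^\perp$. Let $n'$ be even, $v=2^{n'/2}$, and $b\ge20$. A string $y\in\bits^b$ selects a composition $\sigma_y$ of $\lfloor b/3\rfloor$ of these permutations, acting on $\bits^{n'}$. The average $\bW$ of the permutation matrices of the $\sigma_y$ is doubly stochastic, and
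\begin{equation}\label{eq:exp}
\|\bW\bv\|_2\le(5\sqrt2/8)^{\lfloor b/3\rfloor}\|\bv\|_2\le2^{-b/20}\|\bv\|_2\qquad(\bv\perp\one).
\end{equation}

\begin{lemma}\label{lem:half}
There is an absolute constant $C_1\ge1$ with the following property. Let $C_1\log(1/\eta)\le\Delta\le n$ and $\delta\ge0$. From an explicit $(2\Delta,\delta)$-spreading list $\U$ on $\CC^{2^n}$, one obtains an explicit $(\Delta,\delta+\eta)$-spreading list of size at most $\eta^{-C_1}|\U|$.
\end{lemma}
\begin{proof}
If $n\le100\Delta$, use Lemma~\ref{lem:base} with $\beta=1/100$. Otherwise choose an integer $b\in[20\Delta,20\Delta+2]$ such that $n'=n-b$ is even. Since $b/100\le\Delta/4$, the same lemma gives a $(\Delta/4,\eta/3)$-spreading list $\V$ on $\CC^{2^b}$ of size $\eta^{-O(1)}$. Let $\bS$ be the permutation $(w,y)\mapsto(\sigma_y(w),y)$ of $\bits^{n'}\times\bits^b$. The new list is
\[
(\bI\otimes\bV')\,\bS\,(\bI\otimes\bV)\,\bU,\qquad \bU\in\U,\quad\bV,\bV'\in\V .
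\]
By Proposition~\ref{prop:comp}, it suffices to show that the matrices $\bS(\bI\otimes\bV)\bU$ are $(3\Delta/4,\delta+2\eta/3)$-spreading on $n'$ bits.

Fix a unit vector $\bx$, and let $P_1(w)P(y\,|\,w)$ be the distribution defined by $(\bI\otimes\bV)\bU\bx$. Truncate $P_1$ at level $2\Delta$ and each $P(\cdot\,|\,w)$ at level $\Delta/4$. Note that $P_1$ is a marginal of the distribution defined by $\bU\bx$. As in Propositions~\ref{prop:ex}(b) and~\ref{prop:comp}, the measure $\widetilde P_1(w)\widetilde P(y\,|\,w)$ thus has mass at least $1-\delta-\eta/3$ on average over $\bU$ and $\bV$.

Let $Z$ be the image of this measure under $(w,y)\mapsto\sigma_y(w)$. Since $\widetilde P(y\,|\,w)\le2^{\Delta/4-b}$, we have $Z\le2^{\Delta/4}\bW\widetilde P_1$ pointwise. Also $\|\widetilde P_1\|_2^2\le2^{2\Delta-n'}$. Separating the constant component of $\widetilde P_1$ and using (\ref{eq:exp}), we get
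\[
\|Z\|_2^2\le2^{\Delta/2}\big(2^{-n'}+2^{-2\Delta}\,2^{2\Delta-n'}\big)=2^{\Delta/2+1-n'} .
\]
The points where $Z>2^{3\Delta/4-n'}$ therefore carry $Z$-mass at most $2^{1-\Delta/4}\le\eta/3$. Discard them. What remains is bounded by $2^{3\Delta/4-n'}$, lies below the distribution of the first $n'$ bits of $\bS(\bI\otimes\bV)\bU\bx$, and has average mass at least $1-\delta-2\eta/3$. This is the required bound on the excess.
\end{proof}

To prove Theorem~\ref{thm:main}, start from the list consisting of $\bI$, which is $(2^L\Delta,0)$-spreading. For $j=L,L-1,\ldots,1$, apply Lemma~\ref{lem:half} with $2^{j-1}\Delta$ in place of $\Delta$ and with $\eta_j=\eps/(2j^2)$. We have $2^{j-1}\Delta\le n$ and $\log(1/\eta_j)\le2^j\log(1/\eps)$, so the lemma applies when $C\ge2C_1$. The errors sum to less than $\eps$. The final list has size at most $(2L^2/\eps)^{C_1L}\le(L/\eps)^{2C_1L}$. \qed

\section{Proof of Theorem \ref{thm:metric}}\label{sec:metric}

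We finish the construction with the extractor for sources of high min-entropy from \cite{GW}. Let $\U$ be the $(\Delta,\eps/2)$-spreading list of Theorem~\ref{thm:main}, with $\Delta$ a sufficiently large constant multiple of $\log(2/\eps)$. Put $b=\lceil10\Delta+20\log(2/\eps)\rceil$. Let $b'$ be the least integer with $b'\ge b+\Delta+2\log(2/\eps)$ for which $k=n-b'$ is even.

For $a,y\in\FF_{2^{b'}}$, let $h_a(y)$ be the first $b$ bits of $ay$. Let $\bS_a$ be the permutation $(w,y)\mapsto(\sigma_{h_a(y)}(w),y)$ of $\bits^k\times\bits^{b'}$. Our list consists of all products $\bS_a\bU$. It has the stated size because $b'=O(\log(1/\eps))$.

By Proposition~\ref{prop:ex}(a), it suffices to prove the following. If $(w,y)$ has a distribution $P\le2^{\Delta-n}$, then $\sigma_{h_a(y)}(w)$ is within statistical distance $\eps/2$ of uniform on average over $a$.

Let $P_1$ be the distribution of $w$, and let $Z_a$ be that of $(w,h_a(y))$. Two distinct values of $y$ collide under $h_a$ with probability $2^{-b}$. Expanding the square gives
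\[
2^{-b'}\sum_a\sum_{w,z}\big(Z_a(w,z)-2^{-b}P_1(w)\big)^2\le\|P\|_2^2\le2^{\Delta-n}.
\]
By the Cauchy--Schwarz inequality, the average $\ell_1$ distance between $Z_a$ and $2^{-b}P_1$ is at most $2^{(\Delta+b-b')/2}\le\eps/2$. Under $(w,z)\mapsto\sigma_z(w)$, the distribution $2^{-b}P_1$ becomes $\bW P_1$. Since $\|P_1\|_2^2\le2^{\Delta-k}$, (\ref{eq:exp}) shows that $\bW P_1$ has $\ell_1$ distance at most $2^{\Delta/2-b/20}\le\eps/2$ from uniform. The total statistical distance is at most $\eps/2$. \qed

\section{Proof of Theorem \ref{thm:three}}\label{sec:three}

For $B\subseteq\FF_p^*$, let $E^+(B)$ and $E^\times(B)$ count the quadruples in $B^4$ with $y_1+y_2=y_3+y_4$ and $y_1y_2=y_3y_4$, respectively. We use the decomposition of Balog and Wooley \cite{BaW}, with the exponent of Rudnev, Shkredov, and Stevens.

\begin{proposition}[\cite{RSS}]\label{prop:rss}
Every $A\subseteq\FF_p^*$ with $|A|\le p^{5/8}$ has a partition $A=A'\cup A''$ such that
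\[
\max\{E^+(A'),E^\times(A'')\}\le C|A|^{14/5}(\log p)^C .
\]
\end{proposition}

Fix $\tau\in(0,1/18)$ and a unit vector $\bx$. All $o(1)$ terms below refer to $p\to\infty$, and are uniform in $\bx$ and $h$. For $h\in[0,1]$, define
\[
m_i(h)=\max_{|T|\le p^h}\|\bE_T\bU_i\bx\|_2^2,\qquad m(h)=m_1(h)+m_2(h)+m_3(h).
\]
The outcomes of probability less than $p^{-h}$ in the $i$th basis have total probability at least $1-m_i(h)$. Integrating this tail bound gives
\begin{equation}\label{eq:int}
\frac1{\log p}\sum_{i=1}^3H(\bU_i\bx)\ge3-\int_0^1m(h)\,dh .
\end{equation}
For $h\in[1/2,1-\tau]$, put $g=1-h-\tau$. Lemma~\ref{lem:unc} gives $m_i(h)+m_j(g)\le1+O(p^{-\tau/2})$ for $i\ne j$. Summing over $(i,j)=(1,2),(2,3),(3,1)$, we get
\begin{equation}\label{eq:easy}
m(h)+m(g)\le3+o(1).
\end{equation}
We will show that
\begin{equation}\label{eq:gain}
m(h)+m(g)\le2+o(1)\qquad\text{for }\ \tfrac12\le h\le\tfrac59-\tau .
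\end{equation}
The values of $h$ and $g$ in (\ref{eq:easy}) cover $[0,1]$ except for two intervals of length $\tau$, on which $m\le3$. Hence (\ref{eq:easy}) and (\ref{eq:gain}) imply
\[
\int_0^1m(h)\,dh\le3\big(\tfrac12-\tau\big)-\big(\tfrac1{18}-\tau\big)+6\tau+o(1)=\tfrac{13}9+4\tau+o(1).
\]
Since $\tau$ is arbitrary, (\ref{eq:int}) shows that the three entropies sum to at least $(\frac{14}9-o(1))\log p$, as claimed.

It remains to prove (\ref{eq:gain}). Let $T_i$ and $S_i$ be sets attaining $m_i(h)$ and $m_i(g)$, chosen so that $S_1\subseteq T_1$.

\subsection{Splitting the large coordinates}

We first find a partition $T_1\setminus S_1=B_2\cup B_3$ such that
\begin{equation}\label{eq:split}
\|\bE_{T_i}\bU_i\bE_{B_i}\bx\|_2=o(1),\qquad i=2,3 .
\end{equation}
The coordinates of $T_1\setminus S_1$ with $|x_y|\le1/p$ have total norm at most $p^{-1/2}$, and we put them in $B_2$. Divide the others into $O(\log p)$ classes, within each of which $|x_y|$ varies by a factor of at most $2$. On such a class $A$ we have $|x_y|\le2|A|^{-1/2}$. Split $A$ by Proposition~\ref{prop:rss}, and put $A'$ in $B_2$ and $A''$ in $B_3$.

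By orthogonality of the additive characters,
\[
\|\bF\bE_{A'}\bx\|_4^4\le\frac{16\,E^+(A')}{p\,|A|^2}\le p^{4h/5-1+o(1)} .
\]
The Cauchy--Schwarz inequality then gives
\[
\|\bE_{T_2}\bF\bE_{A'}\bx\|_2^4\le|T_2|\,\|\bF\bE_{A'}\bx\|_4^4\le p^{9h/5-1+o(1)}\le p^{-9\tau/5+o(1)} .
\]
The same bound holds for $\|\bE_{T_3}\bU_3\bE_{A''}\bx\|_2^4$, by orthogonality of the multiplicative characters and $|\omega^{y^2}|=1$. Finally, $\rho(\bE_{T_2}(\bU_2-\bF)\bE_{B_2})\le p^h/(p-\sqrt p)=o(1)$. Summing over the classes proves (\ref{eq:split}).

\subsection{Combining the bases}

Let $\bQ=\bU_2^H\bE_{T_2}\bU_2$, $\bR=\bU_3^H\bE_{S_3}\bU_3$, and $B=B_2\cup S_1$. Since $g+h=1-\tau$, Lemma~\ref{lem:unc} shows that $\rho(\bQ\bE_{S_1})$, $\rho(\bR\bE_B)$, and $\rho(\bQ\bR)$ are all $o(1)$. Together with (\ref{eq:split}), this shows that both $\bQ\bE_B\bx$ and $\bR\bE_B\bx$ have norm $o(1)$. With $\bv=\bx-\bE_B\bx$, we obtain
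\[
m_2(h)+m_3(g)=\|\bQ\bv\|_2^2+\|\bR\bv\|_2^2+o(1)\le\|\bv\|_2^2+o(1),
\]
where the last step uses $\rho(\bQ+\bR)\le1+\rho(\bQ\bR)$. Therefore
\[
m_2(h)+m_3(g)+m_1(g)+\|\bE_{B_2}\bx\|_2^2\le1+o(1).
\]
Exchanging the roles of the second and third bases gives
\[
m_3(h)+m_2(g)+m_1(g)+\|\bE_{B_3}\bx\|_2^2\le1+o(1).
\]
Since $\|\bE_{B_2}\bx\|_2^2+\|\bE_{B_3}\bx\|_2^2=m_1(h)-m_1(g)$, the sum of these two inequalities is (\ref{eq:gain}). \qed

\end{document}
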